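# $C^1$-robust tangencies of higher corank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which homoclinic tangencies of corank $c\ge 2$ can be made $C^1$-robust. Such a tangency of a hyperbolic basic set $\Lambda$ becomes robust after an arbitrarily $C^1$-small perturbation if and only if the topological dimension of $\Lambda$ is at least $c^2$. Hence no horseshoe, and in particular no standard blender, has one robustly. A closed manifold carries one if and only if its dimension is at least $c^2+2$, which extends Moreira's theorem to every corank. The method, based on convex integration, also covers heteroclinic and heterodimensional tangencies. Finally, we answer a question of Mints and Turaev by finding an open set where tangencies of corank two are dense but are not $C^r$-robust for any $r\le\infty$.

**Keywords.** blender, convex integration, homoclinic tangency, topological dimension.

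**AMS subject classification.** 37C20, 37C29, 37D05.

## 1 Introduction

Let $\mathcal M$ be a closed connected manifold of dimension $d$. A *basic set* is a compact, transitive, locally maximal hyperbolic set. Its *index* is the rank of its unstable bundle, and it is a *horseshoe* if it is totally disconnected. A *homoclinic tangency* of a basic set $\Lambda$ is a non-transverse intersection of a leaf of $W^u(\Lambda)$ with a leaf of $W^s(\Lambda)$. Its *corank* is the dimension of the intersection of the two tangent spaces.

**Definition 1.1 (Robust tangencies of corank $c$).** A basic set $\Lambda$ of $f$ has a *$C^r$-robust homoclinic tangency of corank $c$* if, for every $g$ that is $C^r$-close to $f$, the continuation $\Lambda_g$ has a homoclinic tangency of corank at least $c$.

Much is known in corank one. Newhouse [18, 19] found $C^2$-robust tangencies on surfaces, and Moreira [17] proved that surfaces have no $C^1$-robust ones. In dimension three and higher they do exist [20, 2]. Bonatti and Díaz [7] obtained them from blenders, which are special horseshoes. Li [15] showed that they arise from $C^r$-small perturbations of any tangency of effective dimension larger than one.

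In higher corank, Barrientos and Raibekas [4, 5] and Asaoka [3] used blenders to build $C^2$-robust tangencies, and Asaoka reached every corank $c\le d/2$. Mints and Turaev [16] showed that tangencies of corank two appear near every tangency to a bi-focus. Li suggested that his blenders, given a center of higher dimension, should produce robust tangencies of higher corank [15, Remark 4.5]. To our knowledge, neither an example nor an obstruction was known in the $C^1$ topology. We give a complete answer. Below, $\dim$ denotes topological (covering) dimension.

**Theorem 1.** *Let $c\ge2$, and let $f\in\mathrm{Diff}^1(\mathcal M)$ have a basic set $\Lambda$ with a homoclinic tangency of corank at least $c$. Then $f$ is a $C^1$-limit of diffeomorphisms $g$ such that $\Lambda_g$ has a $C^1$-robust homoclinic tangency of corank $c$ if and only if*
$$\dim\Lambda\ge c^2 .$$

**Remark 1.2.** Corank one is the only case in which metric properties of $\Lambda$ can make up for a lack of topological dimension. Whatever its central dimension, entropy or Hausdorff dimension, a horseshoe has no $C^1$-robust tangency of corank two. Thus the horseshoes of [3, 4, 5] lose their robustness in $C^1$, and the construction suggested in [15] cannot work in that topology.

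**Theorem 2.** *Let $c\ge1$. Some diffeomorphism of $\mathcal M$ has a basic set with a $C^1$-robust homoclinic tangency of corank $c$ if and only if $d\ge c^2+2$.*

The case $c=1$ consists of the results of [17] and [2, 7]. For $c\ge2$ both implications are new. In the $C^2$ topology the corresponding condition is $d\ge 2c$, by [3].

### 1.1 Tangencies between two basic sets

Let $\Lambda_1,\Lambda_2$ be basic sets, possibly equal. For $p\in W^u(\Lambda_1)\cap W^s(\Lambda_2)$, let $E^u_p,E^s_p$ be the tangent spaces of the two leaves through $p$. The *corank* and the *defect* of $p$ are
$$c(p)=\dim(E^u_p\cap E^s_p),\qquad m(p)=d-\dim(E^u_p+E^s_p).$$
Their difference is $e=\operatorname{ind}\Lambda_1-\operatorname{ind}\Lambda_2$. We write $e_+=\max(e,0)$.

A *stable slice* of $\Lambda$ at $x\in\Lambda$ is a compact neighborhood of $x$ in $\Lambda\cap W^s_{\rm loc}(x)$. Unstable slices are defined in the same way. Put
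$$\nu=\dim(A\times B),$$
where $A$ is a stable slice of $\Lambda_1$ and $B$ is an unstable slice of $\Lambda_2$. By Lemma 2.1, $\nu$ does not depend on the slices, and $\nu=\dim\Lambda$ when $\Lambda_1=\Lambda_2=\Lambda$. So Theorem 1 is a special case of the following result.

**Theorem 3.** *Let $e\ge0$ and $m\ge2$, and let $W^u(\Lambda_1)\cap W^s(\Lambda_2)$ contain a point of defect at least $m$. Then $f$ lies in the closure of a $C^1$-open set of diffeomorphisms for which the continuations have an intersection of defect at least $m$ if and only if*
$$\nu+e\ge m(m+e).$$

The necessity comes from a generic transversality theorem, which holds for all indices.

**Theorem 4.** *There is a residual set $\mathcal R\subset\mathrm{Diff}^1(\mathcal M)$ with the following property. If $\Lambda_1,\Lambda_2$ are basic sets of $f\in\mathcal R$, and $p\in W^u(\Lambda_1)\cap W^s(\Lambda_2)$ has $c(p)\ge1$ and $m(p)\ge2$, then*
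$$c(p)\,m(p)\le\nu+e_+ .$$

For horseshoes $\nu=0$, while $e_+<c(p)$. This gives an analogue of the Kupka–Smale theorem.

**Corollary 5.** *Let $\Lambda_1,\Lambda_2$ be horseshoes of $f\in\mathcal R$. At every $p\in W^u(\Lambda_1)\cap W^s(\Lambda_2)$, either $E^u_p\cap E^s_p=\{0\}$, or $E^u_p+E^s_p$ has codimension at most one.*

Neither alternative can be improved to transversality. The first occurs in robust heterodimensional cycles [6], and the second in the robust tangencies of [7, 15].

### 1.2 Dense tangencies that are never robust

Mints and Turaev asked whether there are open regions where tangencies of corank $c$ are dense but no basic set has them robustly [16, Question 1]. For $C^1$-robustness, Theorem 2 excludes corank two in dimensions four and five. A separate dimension estimate gives a positive answer in every regularity $r\le\infty$.

**Theorem 6.** *Let $d=4$. There is a non-empty $C^1$-open set $\mathcal N\subset\mathrm{Diff}^1(\mathcal M)$ such that, for every $r=1,\dots,\infty$:*

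- *diffeomorphisms with a homoclinic tangency of corank two to a periodic orbit are dense in $\mathcal N\cap\mathrm{Diff}^r(\mathcal M)$;*
- *no basic set of any $f\in\mathcal N\cap\mathrm{Diff}^r(\mathcal M)$ has a $C^r$-robust homoclinic tangency of corank two.*

### 1.3 The mechanism and comparison with blenders

Near a point of corank $c$ and defect $m$, the relative position of two leaves is described by a map $\Phi:\mathbb R^c\to\mathbb R^m$. Intersections of the same type are the solutions of $\Phi=0$, $D\Phi=0$. When $m=c=1$, the second equation can be forced by Rolle's theorem. This is how the folding manifolds of [7, 15] work.

When $m\ge2$, a partial derivative of $\Phi$ can travel around the origin of $\mathbb R^m$ instead of passing through it. A rapid oscillation can therefore keep $D\Phi$ away from zero while hardly moving $\Phi$. This is the corrugation technique of Gromov's convex integration [11, 10], and its cost is small in $C^1$ but not in $C^2$. We apply it to all pairs of leaves at once. It shows that $D\Phi$ can be treated as an arbitrary continuous map from the set of intersection points to $\mathbb R^{mc}$. Whether such a map can have a stable zero is a question of dimension theory.

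The same argument both destroys and creates robust tangencies. For this reason our stabilizing perturbations are only $C^1$-small. We do not know whether they can always be taken $C^r$-small.

Section 2 sets up the local model, and Section 3 contains the corrugation argument. We remove tangencies in Section 4 and create them in Section 5. Theorem 6 is proved in Section 6.

## 2 The local model

### 2.1 Dimension of slices

We use the sum theorem and the following classical facts about non-empty compact metric spaces [13, Chapters III, IV, VI and VIII].

- **(D1)** $\dim(X\times X')\le\dim X+\dim X'$, with equality if $X'$ is a cube. A subset of $\mathbb R^n$ with empty interior has dimension less than $n$.
- **(D2)** If a continuous map $Z\to X$ has totally disconnected fibers, then $\dim Z\le\dim X$.
- **(D3)** If $\dim Z<\kappa$, every continuous map $Z\to\mathbb R^\kappa$ is a uniform limit of maps without zeros.
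- **(D4)** If $\dim X\ge\kappa\ge2$, there are compact sets $Y_0\subset X_0\subset X$ and a continuous map $h:X_0\to\mathbb R^\kappa$, with $|h|=1$ on $Y_0$, that pulls the generator of $H^\kappa(\mathbb R^\kappa,\mathbb R^\kappa\setminus0)$ back to a non-zero Čech class in $H^\kappa(X_0,Y_0;\mathbb Z)$.

To obtain (D4), take $X_0$ of dimension exactly $\kappa$. Some map from a closed subset $Y_0$ to $S^{\kappa-1}$ does not extend over $X_0$, and Hopf's extension theorem says that the obstruction is the stated class.

**Lemma 2.1.** *The number $\nu$ does not depend on the slices, and is unchanged by continuation. If $\Lambda_1=\Lambda_2=\Lambda$, then $\nu=\dim\Lambda$. If $\Lambda$ has a homoclinic tangency, then $\dim\Lambda\le d-2$.*

*Proof.* Let $A$ be a stable slice of a basic set $\Lambda$, and let $x\in\Lambda$. By transitivity, the unstable leaf of some iterate of $x$ meets the relative interior of $A$. Iteration and unstable holonomy then embed a small stable slice at $x$ into $A$. Thus every stable slice is a finite union of compact sets that embed into $A$. The same holds for unstable slices, and the sum theorem shows that $\nu$ is well defined. The conjugacy with a continuation preserves slices. The local product structure gives $\nu=\dim\Lambda$ when $\Lambda_1=\Lambda_2=\Lambda$.

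If a slice contains an open subset of its leaf, then $\Lambda$ is a repeller or an attractor [8, Chapter 4]. All homoclinic points then lie in $\Lambda$, so there is no tangency. Otherwise, (D1) shows that each of the two slices has smaller dimension than its leaf. Hence $\dim\Lambda\le d-2$. ∎

### 2.2 The splitting function

Let $V_1,V_2$ be compact isolating neighborhoods of $\Lambda_1,\Lambda_2$, and fix $n\ge0$. For $g$ close to $f$, put
$$K^u(g)=g^n\Big(\bigcap_{j\ge0}g^j(V_1)\Big),\qquad K^s(g)=\bigcap_{j\ge0}g^{-j}(V_2).$$
These are compact subsets of $W^u(\Lambda_{1,g})$ and $W^s(\Lambda_{2,g})$. They vary upper semicontinuously with $g$, and the tangent spaces of the leaves depend continuously on the point and on $g$. Every orbit of intersection meets $K^u\cap K^s$ when $n$ is large. Let $T_c(g)$ be the set of points of $K^u(g)\cap K^s(g)$ of corank at least $c$. It is compact and upper semicontinuous in $g$.

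Let $p\in K^u(f)\cap K^s(f)$ have corank $c\ge1$ and defect $m\ge1$. Choose smooth coordinates $(t,\xi,\zeta,w)$ centered at $p$, with $t\in\mathbb R^c$ and $w\in\mathbb R^m$, such that
$$E^u_p=\{\zeta=0,\ w=0\},\qquad E^s_p=\{\xi=0,\ w=0\}.$$
Given a $C^1$-small map $\phi$ with values in $\mathbb R^m$ and compact support in the chart, define
$$g_\phi=\psi\circ g,\qquad \psi=\mathrm{id}+(0,0,0,\phi).$$

**Lemma 2.2.** *There exist neighborhoods $U'\subset U$ of $p$, a product of slices $X=A\times B$, and a closed cube $\Delta\subset\mathbb R^c$ centered at $0$, such that every $g$ in a $C^1$-neighborhood of $f$ determines maps*
$$\Phi^g:X\times\Delta\to\mathbb R^m,\qquad P^g:X\times\Delta\to U$$
*with the following properties.*

- **(L1)** *Both maps are $C^1$ in $t$. They and their $t$-derivatives are continuous in $(g,x,t)$. The $t$-coordinate of $P^g(x,t)$ is $t$.*
- **(L2)** *$P^g$ maps the zero set $Z^g$ of $\Phi^g$ injectively into $W^u(\Lambda_{1,g})\cap W^s(\Lambda_{2,g})$, and the image contains $K^u(g)\cap K^s(g)\cap U'$. The corank at $P^g(x,t)$ is $\dim\ker D_t\Phi^g(x,t)$. Moreover, $p=P^f(x_0,0)$ and $(x_0,0)\in Z^f$, where $x_0$ is the pair of base points of the slices.*
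- **(L3)** *If $\phi$ is supported in $U$, then $\Phi^{g_\phi}=\Phi^g+\phi\circ P^g$.*
- **(L4)** *For each $g$ there is $b$ such that the family $\{\Phi^g(x,\cdot)\}_{x\in X}$ is covered by $O(\delta^{-b})$ balls of radius $\delta$ in $C^0(\Delta)$.*

*Proof.* The point $p$ is not in $\Lambda_1\cup\Lambda_2$. Otherwise its two leaves would be those of a single hyperbolic set, and would be transverse. Since its orbit accumulates only on $\Lambda_1\cup\Lambda_2$, it does not return near $p$.

Take $j$ large. Then $f^{-j}(p)$ lies in a small local unstable manifold of some $\alpha_0\in\Lambda_1$, and $f^j(p)$ lies in a small local stable manifold of some $\beta_0\in\Lambda_2$. Let $A$ be a small stable slice at $\alpha_0$, and $B$ a small unstable slice at $\beta_0$. For $\alpha\in A$ and $\beta\in B$, let $\ell^u_\alpha$ and $\ell^s_\beta$ be the plaques near $p$ of $g^j(W^u_{\rm loc}(\alpha_g))$ and $g^{-j}(W^s_{\rm loc}(\beta_g))$.

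The plaques of each family are pairwise disjoint. They depend continuously, in the $C^1$ topology, on the base point and on $g$. By the local product structure, they cover the parts of $K^u(g)$ and $K^s(g)$ near $p$. For a small box $U$, the backward orbits of the plaques $\ell^u_\alpha$ and the forward orbits of the plaques $\ell^s_\beta$ never return to $U$.

The plaques are graphs with small derivatives:
$$\ell^u_\alpha:\ (\zeta,w)=\sigma_\alpha(t,\xi),\qquad \ell^s_\beta:\ (\xi,w)=\tau_\beta(t,\zeta).$$
For $x=(\alpha,\beta)$ and $t\in\Delta$, the equations $\zeta=\sigma^\zeta_\alpha(t,\xi)$ and $\xi=\tau^\xi_\beta(t,\zeta)$ have a unique solution, by contraction. Let $P^g(x,t)$ be the corresponding point of $\ell^u_\alpha$, and put
$$\Phi^g(x,t)=\sigma^w_\alpha(t,\xi)-\tau^w_\beta(t,\zeta).$$
The implicit function theorem gives (L1). Property (L2) follows from the definition and the disjointness of the plaques.

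Passing from $g$ to $g_\phi$ replaces $\ell^u_\alpha$ by $\psi(\ell^u_\alpha)$ and leaves $\ell^s_\beta$ unchanged. Since $\psi$ changes only $w$, this proves (L3).

Finally, two base points whose backward orbits stay close for $k$ steps have exponentially $C^0$-close unstable plaques. The slice $A$ splits into at most exponentially many sets of such points. The same holds for $B$ with forward orbits, and (L4) follows. ∎

We omit the superscript $g$ when it is fixed, and write $\Theta=D_t\Phi$. This map takes values in the space $\mathbb R^{m\times c}$ of matrices, with its Euclidean norm. Intersections of corank $c$ correspond exactly to the zeros of $(\Phi,\Theta)$.

## 3 Corrugations

The next lemma is a special case of the basic lemma of convex integration [11, Section 2.4], [10]. We include its proof.

**Lemma 3.1 (Loops).** *Let $W\subset\mathbb R^d$ be compact and $\Omega\subset W\times\mathbb R^m$ be open. Suppose that each fiber $\Omega_q$ is connected and contains a pair of opposite vectors, and that $\Omega$ has a continuous section $b$. Then there is a smooth map $\gamma:\mathbb R^d\times\mathbb R/\mathbb Z\to\mathbb R^m$ such that*
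$$\int_0^1\gamma(q,\theta)\,d\theta=0,\qquad \gamma(q,\theta)\in\Omega_q\ \text{ for } q\in W.$$
*Moreover, on $W\times\mathbb R/\mathbb Z$, the map $\gamma$ is homotopic to $b$ through maps with values in the fibers $\Omega_q$.*

*Proof.* For each $q$, choose a path in $\Omega_q$ that starts at $b(q)$ and visits two opposite vectors. Prefixing a short segment gives such a path for all nearby points. We obtain a finite open cover $\{O_i\}$ of $W$ and continuous families of paths $\pi_i(q,s)\in\Omega_q$, for $q\in O_i$ and $s\in[0,1]$, such that
$$\pi_i(q,0)=b(q),\qquad \pi_i(q,\tfrac12)=v_i,\qquad \pi_i(q,1)=-v_i .$$
Let $\{\chi_i\}$ be a partition of unity subordinate to the cover. Let $\tilde\chi_i:W\to[0,1]$ be supported in $O_i$ and equal to $1$ on the support of $\chi_i$.

Fix $\eta>0$. Form the loop that, for each $i$ in turn, runs along $s\mapsto\pi_i(q,\tilde\chi_i(q)s)$ and back; outside $O_i$ this path is constant at $b(q)$. The loop pauses for time $(1-\eta)\chi_i(q)/2$ at each of $s=\frac12$ and $s=1$, and spends the remaining time $\eta$ moving.

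This loop depends continuously on $q$. It contracts to $b(q)$ when the $\tilde\chi_i$ are scaled to zero. Its values lie in a compact subset of $\Omega$ that does not depend on $\eta$. The pauses at $v_i$ and $-v_i$ cancel, so its mean is $O(\eta)$. For small $\eta$, we can smooth the family and subtract its mean without leaving $\Omega$. ∎

We now work in the model of Lemma 2.2, for a fixed $g$.

**Proposition 3.2.** *Let $m\ge2$. Let $Y\subset Z$ be compact, and let $\Theta':Y\to\mathbb R^{m\times c}\setminus0$ be continuous, with $|\Theta'-\Theta|<\varepsilon$ on $Y$. Then there are a neighborhood $Y^+$ of $Y$ in $X\times\Delta$ and smooth maps $\phi_k$, compactly supported in $U$, such that:*

1. *$\|\phi_k\|_{C^0}\to0$ and $\|D\phi_k\|\le6c\,\varepsilon$;*
2. *$\Theta_k=D_t(\Phi+\phi_k\circ P)$ has no zeros in $Y^+$;*
3. *$\Theta_k|_Y$ is homotopic to $\Theta'$ through maps without zeros.*

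*Proof.* By (L2), $P$ is a homeomorphism from $Y$ onto $P(Y)$. Transfer $\Theta|_Y$ and $\Theta'$ to $P(Y)$, and extend them to continuous maps $\bar\Theta,\bar\Theta'$ on $U$. Choose $\rho\in(0,\varepsilon)$ and a compact neighborhood $W\subset U$ of $P(Y)$ on which
$$|\bar\Theta'|>\rho,\qquad|\bar\Theta'-\bar\Theta|<\varepsilon .$$

Fix $\eta>0$. Starting from $G_0=\bar\Theta'$, we construct continuous matrices $G_1,\dots,G_c$ on $W$, of norm greater than $\rho$. The matrix $G_j$ differs from $G_{j-1}$ only in column $j$. Columns are denoted by superscripts.

Given $G_{j-1}$, let $\Omega_q$ be the set of $v\in\mathbb R^m$ with $|v|<5\varepsilon$ such that replacing column $j$ of $G_{j-1}(q)$ by $\bar\Theta^j(q)+v$ gives a matrix of norm greater than $\rho$. We check the hypotheses of Lemma 3.1.

- The fiber $\Omega_q$ is the open ball of radius $5\varepsilon$ minus a closed ball, possibly empty, of radius at most $\rho$. It is connected **because $m\ge2$**.
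- The removed ball contains at most one of the four points at distance $4\varepsilon$ from $0$ on two coordinate axes. So $\Omega_q$ contains two opposite vectors.
- The map $b=(\bar\Theta')^j-\bar\Theta^j$ is a section.

Let $\gamma_j$ be given by Lemma 3.1. For a large number $\omega_j$, set
$$\varphi_j(q)=\frac1{\omega_j}\int_0^{\omega_jt_j}\gamma_j(q,\theta)\,d\theta,$$
where $t_j$ is the $j$-th $t$-coordinate of $q$. Since $\gamma_j$ has zero mean, we can choose $\omega_j$ so that, on $W$,
$$|\varphi_j|<\eta,\qquad |D\varphi_j-\gamma_j(q,\omega_jt_j)\,dt_j|<\eta. \tag{1}$$
Define $G_j$ by taking $\bar\Theta^j(q)+\gamma_j(q,\omega_jt_j)$ as column $j$. Then $|G_j|>\rho$, and $G_j$ is homotopic to $G_{j-1}$ through maps without zeros. This completes the induction.

Fix a cutoff $\chi$, independent of $\eta$, supported in the interior of $W$ and equal to $1$ near $P(Y)$. Put $\phi=\chi\sum_j\varphi_j$. By (1),
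$$\|\phi\|_{C^0}=O(\eta),\qquad \|D\phi\|\le5c\,\varepsilon+O(\eta).$$
Choose $Y^+$, independent of $\eta$, so small that $\chi=1$ near $P(Y^+)$ and $|\Theta-\bar\Theta\circ P|<\rho/2$ on $Y^+$. The derivative $D_tP$ is bounded, and the $t$-coordinate of $P$ is $t$. Hence (1) gives
$$|D_t(\Phi+\phi\circ P)-G_c\circ P|<\rho/2+O(\eta)\quad\text{on }Y^+ .$$
For small $\eta$, the map $D_t(\Phi+\phi\circ P)$ therefore has no zeros in $Y^+$. It is linearly homotopic there to $G_c\circ P$, and hence to $\bar\Theta'\circ P$. Let $\eta$ run through a sequence tending to zero. ∎

## 4 Removal of tangencies. Proof of Theorem 4

We first put all pairs of leaves in general position. The counting argument is in the spirit of [17, Lemma 2].

**Lemma 4.1.** *In the model of Lemma 2.2, there are arbitrarily $C^1$-small $\phi$ for which $\dim Z^{g_\phi}\le\nu+e_+$.*

*Proof.* Write $t=(t',t'')\in\Delta'\times\Delta''=\Delta$, where $\dim\Delta'=e_+$. Then $\dim\Delta''=\min(c,m)\le m$. Regard $\Phi$ as a family of maps $\Phi_y:\Delta''\to\mathbb R^m$, indexed by $y\in X\times\Delta'$. The family is uniformly Lipschitz. By (L4), it is covered by $O(\delta^{-b})$ balls of radius $\delta$, for some $b$.

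Fix a coordinate $t''_j$ and a non-degenerate interval $I$, with rational endpoints, in its range. Call $\varphi\in C^1(\Delta'',\mathbb R^m)$ *bad* if, for some $y$, the projection of the zero set of $\Phi_y+\varphi$ to this coordinate contains $I$. By compactness, the bad maps form a closed set.

We show that this set has empty interior. Given $\varphi$, take $l>b$ distinct points $s_1,\dots,s_l\in I$ and smooth functions $\chi_i$ with $\chi_i(s_{i'})=\delta_{ii'}$. If $\varphi+\sum_i\chi_i(t''_j)v_i$ is bad, then for some $y$
$$-v_i\in(\Phi_y+\varphi)(\{t''_j=s_i\}),\qquad i=1,\dots,l .$$
Each set on the right is a Lipschitz image of a cube of dimension less than $m$. Its $\delta$-neighborhood thus has volume $O(\delta)$, uniformly in $y$. So the bad tuples $(v_1,\dots,v_l)$ have measure $O(\delta^{l-b})$ for every $\delta$, and form a null set.

By Baire's theorem, there are arbitrarily small $\varphi$ that are not bad for any $j$ and $I$. For these, the zero set of every $\Phi_y+\varphi$ is totally disconnected. Take $\phi$ equal to $\varphi(t'')$ on $P(X\times\Delta)$ and cut it off in $U$. By (L3), (D2) and (D1),
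$$\dim Z^{g_\phi}\le\dim(X\times\Delta')=\nu+e_+ .$$
∎

**Proposition 4.2.** *If $m\ge2$ and $mc>\nu+e_+$, then the diffeomorphisms $g$ for which $(\Phi^g,\Theta^g)$ has no zeros are open and dense in the neighborhood given by Lemma 2.2.*

*Proof.* Openness follows from (L1). For density, Lemma 4.1 lets us assume that $\dim Z<mc$. By (D3), for any $\varepsilon>0$ there is a map $\Theta'$ on $Z$, without zeros, that is $\varepsilon$-close to $\Theta$. Apply Proposition 3.2 with $Y=Z$. Since $\|\phi_k\|_{C^0}\to0$, all zeros of $\Phi+\phi_k\circ P$ lie in $Y^+$ for large $k$. There $\Theta_k\ne0$. By (L3), the diffeomorphism $g_{\phi_k}$ has the required property, and it is $O(\varepsilon)$-close to $g$. ∎

*Proof of Theorem 4.* Choose a countable family of compact sets that contains a neighborhood basis of every compact subset of $\mathcal M$. Take two members $V_1,V_2$ and integers $e,\nu$. Let $\mathcal B$ be the set of $g$ whose maximal invariant sets in $V_1$ and $V_2$ are basic sets, lie in the interiors of $V_1$ and $V_2$, and have these values of $e$ and $\nu$. The set $\mathcal B$ is open. Every pair of basic sets of every diffeomorphism arises in this way.

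Fix also $n\ge 0$ and $c\ge1$ such that $m=c-e\ge2$ and $mc>\nu+e_+$. There are only countably many choices of all these data. It therefore suffices to show that the open set $\{g\in\mathcal B:T_c(g)=\emptyset\}$ is dense in $\mathcal B$.

The conditions on $c$ persist when $c$ increases, and $T_c$ is empty for $c>d$. By downward induction, we may start from $f\in\mathcal B$ with $T_{c+1}(f)=\emptyset$. All points of $T_c(f)$ then have corank exactly $c$. Cover this compact set by finitely many neighborhoods $U'_i$ from Lemma 2.2. For $g$ close to $f$, the set $T_c(g)$ lies in their union, and each of its points comes from a zero of one of the maps $(\Phi_i^g,\Theta_i^g)$. By Proposition 4.2, none of these finitely many maps has a zero for $g$ in an open and dense subset of a neighborhood of $f$. ∎

## 5 Creation of robust tangencies

### 5.1 Proof of Theorems 3 and 1

Suppose that intersections of defect at least $m$ occur throughout an open set near $f$. This set meets $\mathcal R$, so $m'(m'+e)\le\nu+e$ for some $m'\ge m$. The condition of Theorem 3 is therefore necessary.

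Conversely, put $c=m+e$ and $\kappa=mc$, and assume $\nu+e\ge\kappa$. If the given intersection has defect larger than $m$, apply (L3) with a map $\phi$ that is locally linear in $t$, small, and of suitable rank. This makes the defect exactly $m$. Take the model of Lemma 2.2 at this point, so that $\Phi(x_0,0)=0$ and $\Theta(x_0,0)=0$. Fix a small $\varepsilon>0$.

*Step 1: a large family of almost tangent transverse intersections.* Write $t=(t',t'')\in\mathbb R^e\times\mathbb R^m$. Perturb $f$ with $\phi=\varepsilon t''$, cut off in $U$, and keep the same notation. Now
$$\Phi(x_0,0)=0,\qquad\Theta(x_0,0)=(0,\varepsilon\,\mathrm{Id}).$$
Choose a closed ball $\mathbb D\subset\mathbb R^m$ about $0$ of small radius $\varrho$. Then choose smaller slices at $x_0$ and a small cube about $t'=0$, and call their product $X'$. We can arrange that, for $y\in X'$ and $t''\in\mathbb D$,
$$|\Theta(y,t'')-(0,\varepsilon\,\mathrm{Id})|<\varepsilon/2,\qquad|\Phi(y,0)|<\varepsilon\varrho/4 .$$
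It follows that
$$|\Phi(y,t'')-\varepsilon t''|<\tfrac34\,\varepsilon\varrho, \tag{2}$$
and that $t''\mapsto t''-\Phi(y,t'')/\varepsilon$ is a contraction of $\mathbb D$. Hence $\Phi(y,\cdot)$ has exactly one zero $s(y)$ in $\mathbb D$. It lies in the interior and depends continuously on $y$.

*Step 2: prescribing the derivative.* By Lemma 2.1 and (D1), $\dim X'=\nu+e\ge\kappa$. Take $Y_0\subset X_0\subset X'$ and $h:X_0\to\mathbb R^\kappa=\mathbb R^{m\times c}$ as in (D4). Set
$$Y=\{(y,s(y)):y\in Y_0\},\qquad\Theta'(y,s(y))=\varepsilon h(y).$$
Then $\Theta'$ has no zeros, and $|\Theta'-\Theta|<(2+\sqrt m)\varepsilon$ on $Y$. Proposition 3.2 gives $Y^+$ and maps $\phi_k$ of $C^1$-size $O(\varepsilon)$ for large $k$. Put $\Phi_k=\Phi+\phi_k\circ P$.

*Step 3: the zero is essential.* Let
$$\Sigma=(Y_0\times\mathbb D)\cup(X_0\times\partial\mathbb D).$$
The zeros of $\Phi$ in $\Sigma$ are exactly the points of $Y$. For large $k$, we deform the map $(\Phi_k,\Theta_k):X_0\times\mathbb D\to\mathbb R^{m+\kappa}$ in three stages, none of which has a zero in $\Sigma$.

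1. Deform $\Phi_k$ linearly to $\Phi$. Since $\|\phi_k\|_{C^0}\to0$, the zeros of the first component in $\Sigma$ stay in $Y^+$, where $\Theta_k\ne0$.
2. Deform $\Theta_k$ to $\varepsilon h(y)$. On $Y$, use the homotopy of Proposition 3.2, and extend it by Tietze's theorem. At the other points of $\Sigma$, the first component $\Phi$ does not vanish.
3. Deform $\Phi$ linearly to $\varepsilon t''$. On $Y_0\times\mathbb D$ the second component does not vanish. On $X_0\times\partial\mathbb D$ the first does not vanish, by (2).

The final map is $\varepsilon(t'',h(y))$. It pulls the generator of $H^{m+\kappa}(\mathbb R^{m+\kappa},\mathbb R^{m+\kappa}\setminus0)$ back to the $m$-fold suspension of the class in (D4). This is a non-zero element of $H^{m+\kappa}(X_0\times\mathbb D,\Sigma;\mathbb Z)$.

So $(\Phi_k,\Theta_k)$ pulls the generator back to a non-zero class, and so does every uniformly close map. Each such map has a zero, since a map without zeros would factor through a pair with trivial relative cohomology.

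By (L1) and (L3), this applies to $(\Phi^g,\Theta^g)$ for every $g$ that is $C^1$-close to $f_{\phi_k}$. By (L2), each such $g$ has an intersection of corank $c$ and defect $m$. The total perturbation is $O(\varepsilon)$ in $C^1$. This proves Theorem 3. Theorem 1 is the case $\Lambda_1=\Lambda_2$, by Lemma 2.1. ∎

### 5.2 The dimension threshold. Proof of Theorem 2

For $c=1$, existence when $d\ge3$ is proved in [2, 7]. On a surface, a basic set with a homoclinic tangency is a horseshoe by Lemma 2.1, and Moreira's theorem [17] excludes $C^1$-robustness. On a circle there are no tangencies.

Let $c\ge2$. A robust tangency of corank $c$ gives $c^2\le\dim\Lambda\le d-2$, by Theorem 1 and Lemma 2.1.

Conversely, suppose that $n=d-2\ge c^2$. We construct a basic set of dimension $n$ with a tangency of corank $c$. Basic sets of positive dimension were used to obtain robust non-transversality already in [1, 20, 2].

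Take a hyperbolic matrix $H\in SL(n,\mathbb Z)$ with at least $\lfloor n/2\rfloor\ge c$ eigenvalues on each side of the unit circle. A block sum of $2\times2$ matrices and at most one $3\times3$ matrix will do.

Ding, Liu, Wang and Yao [9] proved that the automorphisms of the standard unknotted torus $\mathbb T^n\subset\mathbb R^{n+2}$ that extend to diffeomorphisms of $\mathbb R^{n+2}$ form a subgroup of finite index. After replacing $H$ by a power, it therefore has an orientation-preserving extension. By the disc theorem, we may take the extension compactly supported.

Up to homotopy, exactly one oriented normal framing of $\mathbb T^n$ has a push-off that induces the zero map from $H_1(\mathbb T^n)$ to $H_1(\mathbb R^d\setminus\mathbb T^n)\cong\mathbb Z$. The extension preserves this class of framings. By uniqueness of tubular neighborhoods, we can isotope it to a diffeomorphism $f$ that has the form
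$$f(\theta,v_1,v_2)=(H\theta,\ 2v_1,\ v_2/2)$$
near the torus. Transplant $f$ to a ball of $\mathcal M$. Then $\Lambda=\mathbb T^n$ is a basic set, and both of its invariant bundles have rank at least $c$.

Choose points $q\in W^u_{\rm loc}(\Lambda)\setminus\Lambda$ and $p\in W^s_{\rm loc}(\Lambda)\setminus\Lambda$ close to $\Lambda$. The compact set
$$K=\Lambda\cup\{f^{-j}(q)\}_{j\ge0}\cup\{f^j(p)\}_{j\ge1}$$
has dimension $d-2$, so its complement is connected. Take a diffeomorphism $\psi$, supported in this complement, that sends $f(q)$ to $p$ and sends $E^u_{f(q)}$ to a plane meeting $E^s_p$ in dimension $c$. For $\psi\circ f$, the set $\Lambda$ is still a basic set, and it has a homoclinic tangency of corank $c$ at $p$. Theorem 1 completes the proof. ∎

## 6 Higher regularity. Proof of Theorem 6

Throughout this section $d=4$.

**Proposition 6.1.** *Let $\Lambda$ be a basic set of $f\in\mathrm{Diff}^r(\mathcal M)$, $1\le r\le\infty$. If $\|\wedge^3Df\|<1$ on $\Lambda$ for some Riemannian metric, then $\Lambda$ has no $C^r$-robust homoclinic tangency of corank two.*

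*Proof.* A tangency of corank two requires index two. The hypothesis is $C^1$-open and smooth diffeomorphisms are dense. So it suffices to show that $C^\infty$-generic diffeomorphisms near $f$ have no such tangency. By the Baire argument of Section 4, we only need to remove the zeros of $(\Phi,\Theta)$ in the model of Lemma 2.2, for a smooth $g$, by a $C^\infty$-small perturbation. Here $c=m=2$, and the plaques are graphs $w=\sigma_\alpha(t)$ and $w=\tau_\beta(t)$.

Use a smooth metric in which the hyperbolic splitting is almost orthogonal, and a high iterate $G$ of $g$. Let $\lambda=\|DG|_{E^s}\|$, let $\gamma_1\ge\gamma_2>1$ be the singular values of $DG|_{E^u}$, and put $J=\gamma_1\gamma_2$. The hypothesis allows us to assume $\lambda J<1/4$ on $\Lambda_g$. This has two consequences.

*The stable planes form a Lipschitz field.* Pulling back by $G$ contracts planes near $E^s$ by about $\lambda/\gamma_2$, while $G$ expands distances by at most about $\gamma_1$. The product is less than $\lambda J$. The invariant section theorem [12] shows that $E^s$ is Lipschitz on $W^s_{\rm loc}(\Lambda_g)$. Thus
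$$D\tau_\beta(t)=S(t,\tau_\beta(t))$$
for a Lipschitz map $S$, which we extend to $\mathbb R^4$.

*The family $\{\sigma_\alpha\}$ has Hausdorff dimension at most one in the $C^1$ metric.* Let $E_k\subset\Lambda_g$ be a maximal $(k,\epsilon)$-separated set for $G$, with $\epsilon$ small. Write $J_k(x)=\prod_{i<k}J(G^ix)$. The volume lemma [8, Chapter 4] gives
$$\sum_{x\in E_k}J_k(x)^{-1}\le C .$$
On graphs with bounded second derivatives, the graph transform contracts the norm $\|\cdot\|_{C^0}+\varsigma\|D\cdot\|_{C^0}$ by a factor at most $2\lambda$, provided $\varsigma$ is small. Hence, if $y$ follows $x\in E_k$ for $k$ steps, the local unstable manifolds of $G^kx$ and $G^ky$ are at $C^1$-distance at most
$$C\prod_{i<k}2\lambda(G^ix)\le C\,2^{-k}J_k(x)^{-1}.$$
This yields covers of $\{\sigma_\alpha\}$ whose diameters have sum $O(2^{-k})$, as claimed.

Now take $\phi=v+Lt$, cut off in $U$, with $(v,L)\in\mathbb R^2\times\mathbb R^{2\times2}$. If the perturbed pair $(\Phi,\Theta)$ has a zero, then for some $\alpha,t,w$,
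$$L=S(t,w)-D\sigma_\alpha(t),\qquad v=w-\sigma_\alpha(t)-Lt .$$
Such pairs $(v,L)$ lie in a Lipschitz image of $\{\sigma_\alpha\}\times[-1,1]^4$, which has Hausdorff dimension at most five. So almost every small $(v,L)\in\mathbb R^6$ removes all the zeros. ∎

*Proof of Theorem 6.* For small $b>0$, consider the orientation-preserving diffeomorphism of $\mathbb C^2=\mathbb R^4$ given by
$$F(x,y)=(h(x)+by,\ bx).$$
Here $h$ is a smooth compactly supported map with $h(x)=3ix$ for $|x|\le1$.

The origin $O$ is a bi-focus. Its multipliers are non-real, with moduli close to $3$ and $b^2/3$. Its unstable and stable eigenlines are $y=\epsilon_1x$ and $x=\epsilon_2y$, where $\epsilon_1,\epsilon_2=O(b)$. The manifold $W^u(O)$ contains the part $|x|\le5/2$ of the first line, and $W^s(O)$ contains the part $|x|\le1$ of the second.

Choose $h(x)=b(\epsilon_2-\epsilon_1)x$ near $x=2$, keeping the $C^1$ norm of $h$ bounded independently of $b$. For $x$ near $2$ we then have
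$$F(x,\epsilon_1x)=(b\epsilon_2x,\ bx)\in W^s(O),$$
so $O$ has a homoclinic tangency. Moreover, $F$ maps a large ball $\mathbb B$ into its interior. Since $DF$ is $b$-close to a matrix of rank at most two, $\|\wedge^3DF\|=O(b)<1$.

Take the time-one map of the gradient flow of a Morse function on $\mathcal M$, and identify a trapping ball around a sink with $\mathbb B$. By the disc theorem, composing with a diffeomorphism supported in the interior of $\mathbb B$ gives $f\in\mathrm{Diff}^\infty(\mathcal M)$ with $f|_{\mathbb B}=F$. For every $g$ that is $C^1$-close to $f$, each basic set either is a fixed point without homoclinic orbits or lies in $\mathbb B$. By Proposition 6.1, none has a $C^r$-robust tangency of corank two.

It remains to obtain the dense tangencies. We use two known results.

- By [15, Theorem 6], a diffeomorphism with a homoclinic tangency to a bi-focus, whose leading stable and unstable multipliers have product of modulus different from one, is a limit of diffeomorphisms for which the bi-focus is homoclinically related to a basic set with a $C^1$-robust homoclinic tangency.
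- By [16, Theorem 2], a $C^r$ diffeomorphism with a homoclinic tangency to a bi-focus is a $C^r$-limit of diffeomorphisms for which that orbit has a homoclinic tangency of corank two.

The first gives a non-empty $C^1$-open set $\mathcal N$ near $f$ on which the robust tangency and the homoclinic relation hold. By the inclination lemma [14], tangencies to the continuation of $O$ are dense in $\mathcal N\cap\mathrm{Diff}^r(\mathcal M)$. By the second result, so are tangencies of corank two. ∎
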